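\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amstext}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The isoperimetric problem in rank two]{Solution of the isoperimetric problem in two irreducible symmetric spaces of rank two}
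\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be one of the Hadamard manifolds $SL(3,\mathbb{H})/Sp(3)$ or $E_{6(-26)}/F_4$. We show that $M$ has, up to isometries, exactly one isoperimetric region of each volume. This region is invariant under the isotropy group of a point and is bounded by a strictly convex analytic sphere. These spheres are the only stable boundaries of bounded smooth domains, and the isoperimetric profile of $M$ is real analytic and strictly concave. As far as we know, the isoperimetric problem had not been solved before in any irreducible symmetric space of non-compact type and higher rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=G/K$ be one of the symmetric spaces $SL(3,\mathbb{H})/Sp(3)$ and $E_{6(-26)}/F_4$. They are irreducible Hadamard manifolds of rank two, of dimensions $14$ and $26$. In this paper we determine all their isoperimetric regions. For every $v>0$ there is a single one of volume $v$, up to isometries. It is invariant under the isotropy group $K$ of a point, and its boundary is a strictly convex sphere, generated by a solution of an explicit ordinary differential equation. As a consequence, the isoperimetric profile $I_M$ is real analytic.

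Ritor\'e \cite{ritore} proved that the profile of every Hadamard manifold is continuous and non-decreasing, and asked for conditions giving more regularity. The profile of a general complete manifold can be discontinuous \cite{np}, and Hass \cite{hass} found Hadamard manifolds with disconnected isoperimetric regions and non-concave profile. That the profile of a Hadamard manifold is at least the Euclidean one was proved in low dimensions by Weil, Kleiner \cite{kleiner} and Croke \cite{croke}, up to dimension nine by Chen, Ghomi and Wang \cite{cgw}, and recently in all dimensions in \cite{openai}, see also \cite{adnr}. These comparison theorems do not identify the isoperimetric regions of a given space, and the spaces in which they are known are few. In constant curvature they are geodesic balls, and geodesic spheres are the only closed stable hypersurfaces \cite{bce}. Hsiang and Hsiang \cite{hh} used reflections in hypersurfaces to study products of Euclidean and real hyperbolic spaces. Hsiang \cite{hsiang} then took up general symmetric spaces of non-compact type, where the basic questions are whether isoperimetric regions are $K$-invariant and whether they are unique. The case of rank one, known as the Gromov--Ros conjecture, is the subject of a recent preprint by Kalaj \cite{kalaj}. Among other homogeneous spaces, $\mathrm{Nil}_3$ has just been treated by Espinar and Mira \cite{em}. We are not aware of an answer to either question, for all volumes, in an irreducible space of rank larger than one.

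Two difficulties appear together in such a space. There are no reflections in hypersurfaces, so the classical symmetrizations cannot be applied. And geodesic spheres are no longer the candidates, so there is no explicit model to compare with. We therefore prove symmetry without any knowledge of the solution, and study the symmetric solutions afterwards.

Our main result is Theorem~\ref{th:main}. The key step towards symmetry is Lemma~\ref{lem:trace}. To each tangent vector $e$ at a point $o$ we attach a vector field $V_e$, tangent to the orbits of the isotropy group of $o$, whose coefficients are the hyperbolic tangents of the restricted roots. We add up second variations over an orthonormal basis of vectors $e$. The sum for the volume element vanishes identically, while the sum for the area element of a hyperplane is negative unless the hyperplane contains the tangent space to the orbit. If $o$ is a suitable median of a set, all the fields $V_e$ preserve its volume to first order. Hence stable sets are $K$-invariant (Lemma~\ref{lem:symmetry}). Summing second variations over a family of ambient fields is an idea of Lawson and Simons \cite{ls}, and the choice of a center goes back to Hersch \cite{hersch}. To our knowledge, angular deformations around a median are also the basis of the rank one argument in \cite{kalaj}, and we claim no priority for that strategy. What is new here is the choice of the fields and the resulting inequality in rank two.

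A $K$-invariant hypersurface is generated by a curve in a Weyl chamber. Stability forces the normal to this curve to point into the chamber, and this rules out singularities (Lemma~\ref{lem:admissible}). For such curves we prove a bound for the curvature (Lemma~\ref{lem:pinch}), which leads to convexity and to the absence of invariant Jacobi fields (Lemmas~\ref{lem:convex} and \ref{lem:max}). Uniqueness then follows by continuation in the mean curvature, in the spirit of the work of Daniel and Mira \cite{dm} in $\mathrm{Sol}_3$ (Lemma~\ref{lem:family}).

The properties of the profile are collected in Theorem~\ref{th:profile}. Theorem~\ref{th:product} extends the symmetry statement to products of $M$ with an arbitrary manifold.

We do not settle the two questions for all symmetric spaces of higher rank. Our proof of symmetry needs the root system $A_2$ with multiplicity at least four, see Remark~\ref{rem:m}. For $SL(3,\rr)/SO(3)$ and $SL(3,\mathbb{C})/SU(3)$, Lemma~\ref{lem:family} provides one candidate for each mean curvature, but we cannot prove that it is isoperimetric.

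\section{Preliminaries}

Throughout this section $M=G/K$ is an irreducible symmetric space of non-compact type with restricted root system $A_2$, where $G$ and $K$ are connected. All roots have the same multiplicity $m\in\{1,2,4,8\}$, and $n=\dim M=3m+2$. The spaces in the introduction are those with $m=4$ and $m=8$. The hypothesis $m\ge4$ will be stated whenever it is used.

We write $|E|$ and $P(E)$ for the volume and the perimeter of a set, and we identify sets that differ by a null set. The profile is $I_M(v)=\inf\{P(E):|E|=v\}$, and a set of positive finite volume attaining this infimum is an \emph{isoperimetric region}. A bounded set $E$ of finite perimeter and positive volume is \emph{stable} if there is $H\in\rr$ with the following property. For the flow $\Phi_t$ of any smooth vector field, the function
\[
F(t)=P(\Phi_t(E))-H\,|\Phi_t(E)|
\]
satisfies $F'(0)=0$, and $F''(0)\ge0$ whenever the derivative of $|\Phi_t(E)|$ vanishes at $t=0$. We shall use these standard facts.
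\begin{enumerate}
\item Isoperimetric regions exist in $M$ for every volume, and they are bounded. This holds in any manifold with cocompact isometry group \cite{morgan-book,ritore-book}.
\item An isoperimetric region has an open representative $E$ whose boundary is the support of the perimeter measure. The boundary is a smooth hypersurface outside a closed set of Hausdorff dimension at most $n-8$, and $P(E,B(x,r))\le Cr^{n-1}$ for all $x$ and all small $r$, with a constant $C$ depending on $E$ \cite{maggi,morgan-reg}.
\item Bounded isoperimetric regions are stable.
\item A smooth part $\Sigma$ of the boundary of a stable set has constant mean curvature $H$, the sum of the principal curvatures for the outer normal $N$. If $q$ is the sum of $\Ric(N,N)$ and the squared norm of the second fundamental form, then
\begin{equation}\label{eq:stab}
\int_\Sigma |\nabla f|^2-qf^2\ge0
\end{equation}
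for all Lipschitz $f$ with compact support and zero mean. For smooth boundaries this is equivalent to stability \cite{bce}.
\end{enumerate}
To see (3), fix a flow $\tilde\Phi_s$ that changes the volume to first order, and choose $H$ so that $P-H|\cdot|$ is stationary along it. Then solve $|\tilde\Phi_{s(t)}\Phi_t(E)|=|E|$ by the implicit function theorem, and use that the perimeter of this family is minimal at $t=0$.

For the structure of $M$ we refer to \cite{helgason}. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition at a point $o$, and $\fa\subset\fp$ a maximal abelian subspace. We give $\fg$ the usual positive definite inner product, for which $\ad\fk$ is skew and $\ad\fp$ is symmetric. We identify $\fa$ with its dual and scale the metric so that the roots have length one. The positive roots are $\alpha$, $\beta$ and $\gamma=\alpha+\beta$, with $\ip{\alpha,\beta}=-1/2$. Sums over $\la$ run over these three roots, and $\sum_\la\la\otimes\la=\frac32\,\mathrm{Id}$. The open chamber $\cC=\{\alpha>0,\ \beta>0\}$ is a sector of angle $\pi/3$.

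Let $K_0$ be the centralizer of $\fa$ in $K$. Then $\fk=\fk_0\oplus\bigoplus_\la\fk_\la$ and $\fp=\fa\oplus\bigoplus_\la\fp_\la$. Choose orthonormal bases $\xi_i$ of $\bigoplus\fk_\la$ and $P_i$ of $\bigoplus\fp_\la$, $1\le i\le 3m$, with associated roots $\la_i$, such that
\[
[Z,\xi_i]=\la_i(Z)P_i,\qquad [Z,P_i]=\la_i(Z)\xi_i,\qquad Z\in\fa.
\]
The polar map $(k,Z)\mapsto k\exp(Z)\,o$ induces a diffeomorphism of $K/K_0\times\cC$ onto an open set $M^\circ$. It sends the left-invariant field $\xi_i$ to $-\sinh\la_i(Z)\,d(k\exp Z)P_i$. So the fields $\xi_i/\sinh\la_i$, together with an orthonormal basis of $\fa$, are orthonormal. The volume element is the product of an invariant measure on $K/K_0$ and $w\,dZ$, where
\[
w=(\sinh\alpha\,\sinh\beta\,\sinh\gamma)^m.
\]
The set $M\setminus M^\circ$ is the union of two smooth images of manifolds with boundary of dimension $2m+1=n-m-1$, one for each wall of $\cC$.

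Put $c_{ijl}=\ip{[\xi_i,\xi_j],\xi_l}$. These numbers are totally antisymmetric, and vanish unless $\la_i,\la_j,\la_l$ are the three different positive roots. Put also $\epsilon_\alpha=\epsilon_\beta=1$, $\epsilon_\gamma=-1$ and $\epsilon_j=\epsilon_{\la_j}$.

\begin{lemma}\label{lem:brackets}
We have
\begin{equation}\label{eq:bracket}
[\xi_j,P_i]=\delta_{ij}\la_j+\epsilon_j\sum_l c_{jil}P_l .
\end{equation}
Moreover, if $\la,\mu,\mu'$ are the three positive roots and $\la_i=\la_{i'}=\la$, then
\begin{equation}\label{eq:cc}
\sum_{\la_j=\mu,\ \la_l=\mu'}c_{ijl}\,c_{i'jl}=\frac m4\,\delta_{ii'}.
\end{equation}
\end{lemma}

\begin{proof}
The $\fa$-component in \eqref{eq:bracket} comes from $\ip{[\xi_j,P_i],Z}=\ip{P_i,[Z,\xi_j]}$. The number $d_{jil}=\ip{[\xi_j,P_i],P_l}$ vanishes unless the three roots are different. In that case, applying $\ad Z$ to $[\xi_j,\xi_i]$ and pairing with $P_l$ gives
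\[
c_{jil}\,\la_l=d_{jil}\,\la_i-d_{ijl}\,\la_j .
\]
The coefficient of $\la_i$ in the expression of $\la_l$ in the basis $\{\la_i,\la_j\}$ is $\epsilon_j$. This proves \eqref{eq:bracket}.

Let $\xi\in\fk_\la$ be a unit vector and $P=[\la,\xi]$. The vectors $\la,\xi,P$ span a copy of $\mathfrak{sl}(2,\rr)$, in whose complexification $\xi$ is conjugate to $\sqrt{-1}\,\la$. This subalgebra preserves the sum of the root spaces of $\pm\mu$ and $\pm\mu'$, where $(\ad\la)^2=1/4$. So $(\ad\xi)^2=-1/4$ there, and $|[\xi,\xi_j]|=1/2$ when $\la_j=\mu$. Since $[\xi,\xi_j]\in\fk_{\mu'}$, summing over $j$ and polarizing in $\xi$ gives \eqref{eq:cc}.
\end{proof}

For $e\in\fp$ we define a vector field on $M$ by
\[
V_e(\exp(X)\,o)=-d(\exp X)_o\big((\sinh\cdot\tanh)(\ad X)\,e\big),\qquad X\in\fp .
\]
It is smooth, because $\sinh\cdot\tanh$ is even and analytic on $\rr$ and $\ad X$ is symmetric. On $M^\circ$ it is the projection of the field
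\begin{equation}\label{eq:Ve}
V_e=\sum_i\tanh\la_i(Z)\,\ip{\Ad(k^{-1})e,P_i}\,\xi_i
\end{equation}
on $K\times\cC$. In particular it is tangent to the orbits of $K$. Let $\Phi^e_t$ be its flow. Given a point of $M$ and a unit vector $N$ at it, let $J_e(t)$ be the Jacobian of $\Phi_t^e$ at that point, and let
\[
A_e(t)=J_e(t)\,\big|(d\Phi^e_t)^{-T}N\big| .
\]
This is the Jacobian of $\Phi_t^e$ on the hyperplane $N^\perp$. At a point of $M^\circ$, we denote by $N_\la$ the component of $N$ in the image of $\fk_\la$. Finally, let
\[
\Psi(Z)=m\sum_\la\log\cosh\la(Z),\qquad Z\in\fa .
\]

\begin{lemma}\label{lem:trace}
At the point $k\exp(Z)\,o\in M^\circ$ we have $\divv V_e=\ip{\nabla\Psi(Z),\Ad(k^{-1})e}$. If $e$ runs over an orthonormal basis of $\fp$, then $\sum_eJ_e''(0)=0$. If $m\ge4$, then also
\begin{equation}\label{eq:trace}
\sum_eA_e''(0)\le-\sum_\la\tanh^4\la(Z)\,|N_\la|^2 .
\end{equation}
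\end{lemma}

\begin{proof}
Write $\varphi_\la=\tanh\la(Z)$ and $s_\la=\sinh\la(Z)$, and abbreviate $\varphi_{\la_i}$, $s_{\la_i}$ to $\varphi_i$, $s_i$. These functions are constant along the flows, and so is $\zeta=\nabla\Psi=\sum_i\varphi_i\la_i$. Let $Y=\Ad(k^{-1})e$, with components $Y_0\in\fa$ and $Y_i=\ip{Y,P_i}$. Since $\xi_jY=-[\xi_j,Y]$, formula \eqref{eq:bracket} gives
\begin{equation}\label{eq:dY}
\xi_jY_i=\delta_{ij}\la_j(Y_0)+\epsilon_j\sum_lc_{jil}Y_l .
\end{equation}
Left-invariant fields preserve the Haar measure, so $\divv V_e=\sum_i\varphi_i\,\xi_iY_i=\ip{\zeta,Y}$.

Along the flow, $Y'=-\sum_l\varphi_lY_l[\xi_l,Y]$. All the sums over $e$ below are traces of quadratic forms. Thus we may assume that, at $t=0$, $Y$ runs over an orthonormal basis of $\fa$ and the vectors $P_l$. Then
\[
\sum_eY'=-\sum_l\varphi_l[\xi_l,P_l]=-\zeta .
\]
From $J_e'=\ip{\zeta,Y}J_e$ we obtain $\sum_eJ_e''(0)=|\zeta|^2-|\zeta|^2=0$.

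Let $\omega(t)$ be the covector obtained by transporting $\ip{N,\cdot}$ with the flow. We pull it back to $K\times\cC$, where it vanishes on $\fk_0$. Let $\nu=(\nu_0,\nu_j)$ be its orthonormal components, with $\nu_0\in\fa$ and $\nu_j=\omega(\xi_j)/s_j$. For any vector field $U$, the derivative of $\omega(U)$ along the flow is $\omega([V_e,U])$. Hence \eqref{eq:Ve} and \eqref{eq:dY} give $\nu'=\cT(Y)\nu$, where
\begin{align*}
(\cT(Y)\nu)_0&=-\sum_lY_l\,s_l\nu_l\,\nabla\varphi_l,\\
(\cT(Y)\nu)_j&=-\varphi_j\la_j(Y_0)\,\nu_j+\sum_{l,i}Y_l\,c_{lji}\,(\varphi_l-\epsilon_j\varphi_i)\frac{s_i}{s_j}\,\nu_i .
\end{align*}
Now $A_e=J_e|\nu|$ and $\nu''=\cT(Y)^2\nu+\cT(Y')\nu$. At $t=0$ we have $|\nu|=1$ and $\sum_eJ_e'\,|\nu|'=\ip{\cT(\zeta)\nu,\nu}$. Therefore
\[
\sum_eA_e''(0)=\ip{\cT(\zeta)\nu,\nu}+\sum_Y\Big(|\cT(Y)\nu|^2+\ip{\cT(Y)^2\nu,\nu}-\ip{\cT(Y)\nu,\nu}^2\Big).
\]
We discard the last square and compute the other terms. The first one and those with $Y\in\fa$ add up to
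\[
\sum_\la\big(2\varphi_\la^2-\varphi_\la\ip{\la,\zeta}\big)|N_\la|^2 .
\]
For $Y=P_l$ we use \eqref{eq:cc}. Below, $(\mu,\mu')$ runs over the two orderings of the positive roots different from $\la$:
\begin{align*}
\sum_l|\cT(P_l)\nu|^2&=\sum_\la s_\la^2\Big(|\nabla\varphi_\la|^2+\frac m4\sum_{(\mu,\mu')}\frac{(\varphi_\mu-\epsilon_{\mu'}\varphi_\la)^2}{s_{\mu'}^2}\Big)|N_\la|^2,\\
\sum_l\ip{\cT(P_l)^2\nu,\nu}&=-\frac m4\sum_\la\sum_{(\mu,\mu')}(\varphi_\mu-\epsilon_\la\varphi_{\mu'})(\varphi_\mu-\epsilon_{\mu'}\varphi_\la)\,|N_\la|^2 .
\end{align*}
The component $\nu_0$ does not appear in the second line because $(\cT(P_l)\nu)_l=0$.

Put $D_\alpha=\varphi_\gamma-\varphi_\beta$, $D_\beta=\varphi_\gamma-\varphi_\alpha$ and $D_\gamma=\varphi_\alpha+\varphi_\beta$. For each of the three choices of $\la$ one checks that
\begin{gather*}
\ip{\la,\zeta}=m\big(\varphi_\la+\tfrac12D_\la\big),\qquad(\varphi_\mu-\epsilon_{\mu'}\varphi_\la)^2=D_{\mu'}^2,\\
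\sum_{(\mu,\mu')}(\varphi_\mu-\epsilon_\la\varphi_{\mu'})(\varphi_\mu-\epsilon_{\mu'}\varphi_\la)=D_\la^2-2\varphi_\la D_\la .
\end{gather*}
Consequently $\sum_eA_e''(0)\le\sum_\la Q_\la\,s_\la^2\,|N_\la|^2$, with
\[
Q_\la=(2-m)\frac{\varphi_\la^2}{s_\la^2}+|\nabla\varphi_\la|^2+\frac m4\Big(\frac{D_\mu^2}{s_\mu^2}+\frac{D_{\mu'}^2}{s_{\mu'}^2}-\frac{D_\la^2}{s_\la^2}\Big).
\]
Let $h_\la=1/\cosh^2\la(Z)\in(0,1)$. The addition formula for $\tanh$ gives $D_\la^2/s_\la^2=h_\mu h_{\mu'}$, so
\begin{equation}\label{eq:Q}
Q_\la=(2-m)h_\la+h_\la^2+\frac m4\,(h_\la h_\mu+h_\la h_{\mu'}-h_\mu h_{\mu'}).
\end{equation}
The last bracket equals $h_\la-h_\la(1-h_\mu)(1-h_{\mu'})-(1-h_\la)h_\mu h_{\mu'}$, which is at most $h_\la$. For $m\ge4$ it follows that
\[
Q_\la\le h_\la\big(h_\la+2-\tfrac34m\big)\le-h_\la(1-h_\la).
\]
Since $s_\la^2h_\la(1-h_\la)=\tanh^4\la(Z)$, this proves \eqref{eq:trace}.
\end{proof}

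\begin{remark}\label{rem:m}
As $Z\to0$, the coefficient \eqref{eq:Q} tends to $3-3m/4$. This is positive for $m=1,2$, so the argument does not apply to these two spaces.
\end{remark}

\begin{lemma}\label{lem:symmetry}
Let $m\ge4$. Every stable set $E\subset M$ is invariant under the isotropy group of some point.
\end{lemma}

\begin{proof}
Define a $G$-invariant function $\psi$ on $M\times M$ by
\[
\psi(o,\exp(X)\,o)=\log\det\big(\cosh(\ad X)|_\fp\big).
\]
It is smooth, and $\psi(o,k\exp(Z)\,o)=\Psi(Z)$. Since $\Psi$ is proper and $E$ is bounded, the function $p\mapsto\int_E\psi(p,x)\,dx$ attains its minimum. We take a minimum point as the origin $o$.

By invariance, $\psi(\exp(te)\,o,x)=\psi(o,\exp(-te)\,x)$. In polar coordinates, the Killing field generated by $e$ has $\fa$-component $(\Ad(k^{-1})e)_0$. Hence the derivative of this expression at $t=0$ is $-\divv V_e(x)$, by Lemma~\ref{lem:trace}. So $\int_E\divv V_e=0$ for all $e\in\fp$, and stability applies to every $V_e$.

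The perimeter of $\Phi_t^e(E)$ is the integral of $A_e(t)$ over the reduced boundary $\ptl^*E$, with $N$ the outer normal \cite[Chap.~17]{maggi}. The set $M\setminus M^\circ$ has vanishing $(n-1)$-dimensional measure. Adding the stability inequalities over a basis and using Lemma~\ref{lem:trace}, we get
\[
0\le\int_{\ptl^*E}\sum_eA_e''(0)-H\int_E\sum_eJ_e''(0)\le-\int_{\ptl^*E}\sum_\la\tanh^4\la\,|N_\la|^2 .
\]
Thus $N$ is orthogonal to the orbits of $K$ almost everywhere on $\ptl^*E$. This means that the distributional derivative of $\chi_E$ along each Killing field in $\fk$ is zero. As $K$ is connected, $E$ is $K$-invariant.
\end{proof}

We turn to $K$-invariant hypersurfaces. Inside $M^\circ$, such a hypersurface is generated by a curve $\Gamma\subset\cC$. We parametrize $\Gamma$ by arc length $s$, with unit tangent $T$, unit normal $N$ and curvature $\ka$, so that $N'=\ka T$ and $T'=-\ka N$. The area element is a multiple of $w\,ds$. The principal curvatures are $\ka$ and $\ka_\la=\la(N)\coth\la$, the latter with multiplicity $m$. So the mean curvature is
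\begin{equation}\label{eq:cmc}
H=\ka+m\sum_\la\la(N)\coth\la=\ka+\ip{\nabla\log w,N}.
\end{equation}
Consider the positive definite form
\[
\cB=-\nabla^2\log w=m\sum_\la\frac{\la\otimes\la}{\sinh^2\la},
\]
which we also regard as an endomorphism of $\fa$. Since $\Ric(N,N)=-m\sum_\la\la(N)^2$, the potential in \eqref{eq:stab} is $q=\ka^2+\cB(N,N)>0$. On invariant functions, the Jacobi operator is $Lf=w^{-1}(wf')'+qf$. When $H$ is constant, differentiation of \eqref{eq:cmc} gives
\begin{equation}\label{eq:LN}
(w\ka)'=w\,\cB(N,T),\qquad LN=\cB N .
\end{equation}

An \emph{admissible sphere} is a smooth $K$-invariant radial graph
\[
\{\exp(R(u)u)\,o:u\in\fp,\ |u|=1\},\qquad R>0,
\]
of constant mean curvature, whose outer normal $N$ along the generating curve belongs to $\overline{\cC}$.

\begin{lemma}\label{lem:admissible}
Let $m\ge4$, and let $E$ be a $K$-invariant set which is either an isoperimetric region or a stable domain with smooth boundary. Then $\ptl E$ is an admissible sphere.
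\end{lemma}

\begin{proof}
The singular set of $\ptl E$ is $K$-invariant and the orbits in $M^\circ$ have dimension $n-2$. By (2), $\ptl E\cap M^\circ$ is smooth. It is generated by a bounded curve $\Gamma$, properly embedded in $\cC$ and possibly disconnected.

Let $\eta=\eta_\varepsilon$ be the function on $\Gamma$ that vanishes where $\min\{\alpha,\beta\}\le\varepsilon$, equals $1$ where $\min\{\alpha,\beta\}\ge2\varepsilon$, and is affine in $\min\{\alpha,\beta\}$ in between. The part of $\ptl E$ where $\eta\ne1$ lies within distance $2\varepsilon$ of $M\setminus M^\circ$. It is covered by $O(\varepsilon^{-2m-1})$ balls of radius $3\varepsilon$, so its area is $O(\varepsilon^m)$. Hence
\begin{equation}\label{eq:cutoff}
\int_\Gamma(\eta')^2\,w\,ds=O(\varepsilon^{m-2})\to0 .
\end{equation}
Since $q>0$, for small $\varepsilon$ the restriction of $\eta$ to any given component of $\Gamma$ makes the integral in \eqref{eq:stab} negative. Two components would then give a function of zero mean violating \eqref{eq:stab}. So $\Gamma$ is connected.

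For $\fa$-valued functions put
\[
\cI(F_1,F_2)=\int_\Gamma\big(\ip{F_1',F_2'}+\cB(F_1,F_2)-q\ip{F_1,F_2}\big)\,w\,ds .
\]
If $F$ is Lipschitz with compact support, the functions $\ip{\Ad(k)F(s),e}$ have zero mean, because $K$ fixes no nonzero vector of $\fp$. Adding \eqref{eq:stab} for these functions over an orthonormal basis of $\fp$, we get $\cI(F,F)\ge0$. By \eqref{eq:LN}, we also have $\cI(N,F)=0$.

Write $N=N_1+N_2$, where $N_1$ is the nearest point to $N$ in $\overline\cC$. The plane $\fa$ is divided into $\overline\cC$, where $N_2=0$, its polar cone, where $N_1=0$, and two open sectors of angle $\pi/2$. In one of these sectors, $N_1$ lies on the wall $\alpha=0$ and $N_2=-t\alpha$ with $t>0$. There
\[
\cB(N_1,N_2)=\frac{mt}{2}\,\beta(N_1)\Big(\frac1{\sinh^2\beta}-\frac1{\sinh^2\gamma}\Big)>0,
\]
and the other sector is symmetric. Moreover $\ip{N_1,N_2}$, $\ip{N_1,N_2'}$ and $\ip{N_1',N_2'}$ vanish almost everywhere. This is clear inside each of the four sectors, and $N'=0$ almost everywhere on the set where $N$ lies on one of the separating rays. Using $\cI(N,\eta^2N_1)=0$, we find
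\[
0\le\cI(\eta N_1,\eta N_1)=\int_\Gamma\big((\eta')^2|N_1|^2-\eta^2\,\cB(N_1,N_2)\big)\,w\,ds .
\]
By \eqref{eq:cutoff}, $N$ never enters the two open sectors. The same argument applies to $-N$. The only directions left are those of $\overline\cC$ and $-\overline\cC$. By connectedness, one of $\pm N$ lies in $\overline\cC$ along all of $\Gamma$.

For a suitable orientation we then have $\alpha(T)\ge1/2$ and $\beta(T)\le-1/2$. So $\Gamma$ is an arc of finite length joining the two walls, and neither endpoint is the origin. Its normal line makes an angle of at most $\pi/3$ with the position vector. Thus $\Gamma$ is a Lipschitz radial graph. Since $E$ is bounded, it corresponds to the region between $\Gamma$ and the origin, and $N\in\overline\cC$. Therefore $\ptl E$ is the radial graph of a positive $K$-invariant Lipschitz function on the unit sphere of $\fp$. This function is a weak solution of the constant mean curvature equation with bounded gradient, so it is smooth by the De Giorgi--Nash and Schauder theories \cite{gt}.
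\end{proof}

In the next three lemmas we fix an admissible sphere, and $m$ is arbitrary. Its generating curve, parametrized on $[0,\ell]$, runs from the wall $\alpha=0$ to the wall $\beta=0$. It extends smoothly by reflection in the walls, and so meets them orthogonally. Let $x$, $y$ and $z=x+y$ be the values of $\alpha$, $\beta$ and $\gamma$ along the curve, and write $C_x=\coth x$, and so on. Put
\begin{gather*}
a=\alpha(N),\qquad b=\beta(N),\qquad c=a+b,\\
\tau=x'=\frac{a+2b}{\sqrt3},\qquad\sigma=-y'=\frac{2a+b}{\sqrt3},\qquad\rho=z'=\frac{b-a}{\sqrt3}.
\end{gather*}
Then $a'=\ka\tau$, $b'=-\ka\sigma$ and $\sigma-\rho=\sqrt3\,a$. Exchanging $\alpha$ with $\beta$ and reversing $s$ exchanges $(x,a,\tau)$ with $(y,b,\sigma)$ and changes the sign of $\rho$. We refer to this as \emph{the symmetry}. We have $\cB N=m(p\alpha+r\beta)$, where
\[
p=\frac a{\sinh^2x}+\frac c{\sinh^2z},\qquad r=\frac b{\sinh^2y}+\frac c{\sinh^2z}.
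\]
By \eqref{eq:LN},
\begin{equation}\label{eq:La}
La=m\,(p-r/2).
\end{equation}
At an interior zero of $a\ge0$, the left side of \eqref{eq:La} would be nonnegative and the right side negative. Hence $a>0$, and likewise $b>0$, on $(0,\ell)$.

\begin{lemma}\label{lem:pinch}
On $(0,\ell)$ we have $\ka\le\frac32\,\ka_\la$ for $\la=\alpha,\beta,\gamma$.
\end{lemma}

\begin{proof}
Set
\[
u=\ka_\alpha-\ka,\qquad\delta=\ka_\beta-\ka_\alpha,\qquad\vartheta=\frac by-\frac ax .
\]
The addition formula for $\coth$ gives
\begin{equation}\label{eq:kgamma}
\ka_\gamma-\ka_\alpha=\delta\,C_z\tanh y+a\tanh y .
\end{equation}
Together with the symmetry, this shows that $\ka_\gamma\ge\min\{\ka_\alpha,\ka_\beta\}$. So it is enough to consider $\alpha$ and $\beta$.

Differentiating $\ka_\la$, we find
\begin{equation}\label{eq:dk}
\ka_\la'=\la(T)\big(\la(N)-(\ka_\la-\ka)\coth\la\big).
\end{equation}
We have $\ka'=-m\sum_\la\ka_\la'$, $\sum_\la\la(T)\la(N)=0$ and $w'/w=m(\tau C_x-\sigma C_y+\rho C_z)$. It follows that
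\begin{equation}\label{eq:du}
(wu\sinh x)'=w\sinh x\,(\tau a+m\Theta),
\end{equation}
where, by \eqref{eq:kgamma},
\[
\Theta=\sigma C_y\delta-\rho C_z(\ka_\gamma-\ka_\alpha)=\delta\,(\sigma C_y-\rho\,C_z^2\tanh y)-\rho\,a\,C_z\tanh y .
\]
Suppose that $\delta\ge0$. If $\rho\le0$, then $\Theta\ge0$. If $\rho>0$, then $C_z\le C_y$ implies
\begin{equation}\label{eq:Theta}
\Theta\ge a\,(\sqrt3\,\delta\,C_y-\rho\,C_z\tanh y)\ge\frac a{\sqrt3}\,\big(3\delta C_y-(b-a)\big).
\end{equation}

\emph{Step 1. If $\delta\ge0$ and $\vartheta\ge0$, then $\Theta\ge0$.} By \eqref{eq:Theta}, it suffices to prove that $3C_y(bC_y-aC_x)\ge b-a$ when $b>a$. This is clear if $y\le x$. If $x<y$, the pair $(a,b)$ lies in the cone generated by $(0,1)$ and $(x,y)$, and the inequality is linear in $(a,b)$. It holds at $(0,1)$. To check it at $(x,y)$, note that $g(t)=t\coth t$ is increasing and convex, with $g(0)=1$. Hence
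\[
3C_y\,\frac{g(y)-g(x)}{y-x}\ge3C_y\Big(C_y-\frac1y\Big)\ge1 .
\]
The last inequality is $t(2+\cosh t)\ge3\sinh t$ for $t=2y$, which follows by comparing Taylor coefficients.

\emph{Step 2. If $\delta\ge0$ and $\vartheta\ge0$, then $u>0$.} Let $\mathcal Z$ be the closed subset of $(0,\ell)$ defined by $\delta\ge0$, $\vartheta\ge0$ and $u\le0$. At a point of $\mathcal Z$, the derivative in \eqref{eq:du} is positive by Step 1. If $\delta=0$ at that point, then \eqref{eq:dk} gives
\[
\delta'=-\sigma(b-uC_y)-\tau(a-uC_x)<0 .
\]
If $\vartheta=0$ at that point, then $\ka\ge\ka_\alpha>a/x=b/y$, and
\[
\vartheta'=-\frac\sigma y\Big(\ka-\frac by\Big)-\frac\tau x\Big(\ka-\frac ax\Big)<0 .
\]
So $\mathcal Z$ contains a left neighborhood of each of its points. If it is not empty, it therefore contains an interval $(0,s_0]$. On this interval $wu\sinh x$ is strictly increasing, and it tends to zero as $s\to0$. Thus $u(s_0)>0$, a contradiction.

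By Step 2 and the symmetry, $\ka<\min\{\ka_\alpha,\ka_\beta\}$ wherever $\delta\vartheta\ge0$.

\emph{Step 3. The case $\delta\vartheta<0$.} By the symmetry we may work on a component of the open set $\{\delta>0,\ \vartheta<0\}$. There $(a/x)g(x)<(b/y)g(y)$ and $a/x>b/y$, so $x<y$. Then $\delta>0$ gives $b>a$, that is, $\rho>0$. Consequently
\[
w'/w\ge m\rho\,(C_y+C_z)\ge2m\rho\,C_z,\qquad\Theta\ge-\rho\,a\,C_z .
\]
Let $v=u+a/2$. At a point where $v<0$ we have $\ka>0$, and \eqref{eq:du} gives
\[
(wv\sinh x)'=w\sinh x\,\Big(\tau a+m\Theta+\frac12\Big(\ka\tau+a\tau C_x+a\,\frac{w'}w\Big)\Big)>0 .
\]
At the left endpoint of the component, either $s=0$ or $\delta\vartheta=0$. In both cases $wv\sinh x\ge0$. Hence $v\ge0$ on the whole component, and
\[
\ka\le\ka_\alpha+a/2\le\tfrac32\,\ka_\alpha<\tfrac32\,\ka_\beta .\qedhere
\]
\end{proof}

We shall write $n_\la=2\ka_\la-\ka$. By Lemma~\ref{lem:pinch}, $n_\la\ge\ka_\la/2>0$ on $(0,\ell)$. A direct computation gives
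\begin{equation}\label{eq:pr}
p'=-\frac{\tau n_\alpha}{\sinh^2x}-\frac{\rho n_\gamma}{\sinh^2z},\qquad r'=\frac{\sigma n_\beta}{\sinh^2y}-\frac{\rho n_\gamma}{\sinh^2z}.
\end{equation}

\begin{lemma}\label{lem:convex}
The quotient $p/r$ is strictly decreasing on $(0,\ell)$. The function $S=\cB(N,T)=m(p\tau-r\sigma)$ has exactly one zero $s_1\in(0,\ell)$. We have $\ka>0$ on $[0,\ell]$, and the second fundamental form of the sphere is positive definite.
\end{lemma}

\begin{proof}
By \eqref{eq:pr},
\[
r'p-p'r=\frac{\sigma n_\beta\,p}{\sinh^2y}+\frac{\tau n_\alpha\,r}{\sinh^2x}+\frac{\rho n_\gamma\,(r-p)}{\sinh^2z}.
\]
To prove that this is positive we may assume, by the symmetry, that $\rho\ge0$. We have $p\ge a/\sinh^2x$, $r\ge(a+2b)/\sinh^2z$ and $r-p\ge-a/\sinh^2x$. Hence
\[
\sinh^2x\,\sinh^2z\,(r'p-p'r)\ge\sigma n_\beta a+\tau n_\alpha(a+2b)-\rho n_\gamma a .
\]
Now $n_\gamma\le n_\beta+2aC_z$, $n_\alpha\ge aC_z/2$, $\tau\ge2\rho$ and $a+2b\ge3a$. So the right side is at least $(\sigma-\rho)n_\beta a+\rho a^2C_z>0$.

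Next we show that $S'<0$ at every zero of $S$. We have
\[
S'=\ka\,\big(\cB(T,T)-\cB(N,N)\big)-2m\sum_\la\frac{\ka_\la\,\la(T)^2}{\sinh^2\la}.
\]
If $\ka\ge0$, this is negative by Lemma~\ref{lem:pinch}. If $\ka<0$, it suffices to see that $\cB(T,T)\ge\cB(N,N)$. The form $\cB$ is a multiple of the identity plus $B_1\,\alpha\otimes\alpha+B_2\,\beta\otimes\beta$, with $B_1,B_2>0$. The condition $S=0$ says that $B_1a\tau=B_2b\sigma=:B$. Since $\tau\sigma>ab$,
\[
\cB(T,T)-\cB(N,N)=B\Big(\frac\tau a-\frac b\sigma+\frac\sigma b-\frac a\tau\Big)>0 .
\]

The function $w\ka$ vanishes at both endpoints and $(w\ka)'=wS$. So $S$ has a zero $s_1$. By the previous paragraph this zero is unique, and $S$ is positive before it and negative after it. Hence $\ka>0$ on $(0,\ell)$.

The function $a$ extends to a smooth odd function near $s=0$. If $\ka(0)=0$, then $a=O(s^3)$ and $p/r\to1/2$ as $s\to0$. This is impossible, because $p/r$ is decreasing and its value at $s_1$ is $\sigma/\tau>1/2$. So $\ka(0)>0$, and likewise $\ka(\ell)>0$. Finally, $\ka_\alpha\to\ka(0)$ as $s\to0$ and $\ka_\beta\to\ka(\ell)$ as $s\to\ell$. Hence all the principal curvatures are bounded below by a positive constant.
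\end{proof}

\begin{lemma}\label{lem:max}
Let $f$ be a smooth $K$-invariant function on the sphere, regarded as a function on $[0,\ell]$.
\begin{enumerate}
\item[(i)] If $0<s_2\le s_1$, $Lf\ge0$ on $(0,s_2)$ and $f(s_2)\le0$, then $f\le0$ on $[0,s_2]$. The symmetric statement holds on $[s_2,\ell]$ when $s_1\le s_2<\ell$.
\item[(ii)] If $Lf=0$, then $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=-\ip{N,T(s_1)}$. The normal turns monotonically through a total angle $\pi/3$, so $g>0$ on $[0,s_1)$. By \eqref{eq:LN},
\[
Lg=-m\big(p\,\tau(s_1)-r\,\sigma(s_1)\big).
\]
This vanishes at $s_1$, and it is negative on $(0,s_1)$ because $p/r$ is decreasing.

If (i) fails, let $(t_1,t_2)$ be a component of $\{f>0\}\cap(0,s_2)$. Then $f(t_2)=0$, and either $f(t_1)=0$ or $w(t_1)=0$. This gives the contradiction
\[
0<\int_{t_1}^{t_2}(gLf-fLg)\,w\,ds=\big[w(gf'-fg')\big]_{t_1}^{t_2}\le0 .
\]

To prove (ii) we may assume that $f(s_1)\ge0$. Applying (i) to $-f$ on both sides of $s_1$, we get $f\ge0$. Since $\int qfw\,ds=\int(Lf)\,w\,ds=0$ and $q>0$, it follows that $f=0$.
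\end{proof}

\begin{lemma}\label{lem:family}
Let $m\in\{1,2,4,8\}$. Every admissible sphere has mean curvature $H>2m$, and for each $H>2m$ there is exactly one admissible sphere $\Sigma_H$ with mean curvature $H$. It depends analytically on $H$, and the volume $\mathcal V(H)$ that it encloses satisfies $\mathcal V'(H)<0$.
\end{lemma}

\begin{proof}
At the point of the generating curve where $a=b=1/2$, equation \eqref{eq:cmc} and Lemma~\ref{lem:convex} give $H>2m$.

Let $\mathcal S$ be the set of functions $R$ whose graphs are admissible spheres. We regard it as a subset of the space of $K$-invariant $C^{2,1/2}$ functions on the unit sphere of $\fp$. We claim that $H:\mathcal S\to(2m,\infty)$ is a proper local homeomorphism.

The mean curvature operator is an analytic map from the positive functions in this space to the invariant $C^{0,1/2}$ functions. Its linearization at $R\in\mathcal S$ is $\dot R\mapsto-L(\ip{\ptl_r,N}\dot R)$, where $\ptl_r$ is the unit radial field. This operator is Fredholm of index zero, and it is injective by Lemma~\ref{lem:max}. By the implicit function theorem, the invariant constant mean curvature graphs near $R$ form an analytic curve parametrized by $H$. Their generating curves have positive curvature, by Lemma~\ref{lem:convex} and continuity, and meet the walls orthogonally. So they are admissible.

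For $R\in\mathcal S$, the angle between $N$ and $\ptl_r$ is at most $\pi/3$. Thus $|\nabla\log R|\le\sqrt3$ and $\max R\le e^{\pi/\sqrt3}\min R$. By \eqref{eq:cmc} and the inequalities $1\le t\coth t\le1+t$, the mean curvature of a geodesic sphere of radius $t$ lies between $(n-1)/t$ and $2m+(n-1)/t$. Comparing at the maximum and at the minimum of $R$, we obtain
\begin{equation}\label{eq:size}
\max R\ge\frac{n-1}H,\qquad\min R\le\frac{n-1}{H-2m}.
\end{equation}
So $\log R$ is bounded in $C^1$ when $H$ stays in a compact subset of $(2m,\infty)$. Elliptic estimates \cite{gt} then bound all its derivatives. Since the condition $N\in\overline\cC$ is closed, the claim follows.

Hence the number of admissible spheres with mean curvature $H$ is finite and independent of $H\in(2m,\infty)$. To compute it, multiply distances by $H$ and let $H\to\infty$. In normal coordinates, the rescaled metrics depend smoothly on $1/H$ and tend to the Euclidean one. By \eqref{eq:size} and the same estimates, any sequence of rescaled admissible spheres subconverges smoothly to a $K$-invariant embedded hypersurface of $\fp$ with mean curvature $1$. By Alexandrov's theorem \cite{alexandrov}, the limit is the round sphere of radius $n-1$ centered at the origin. The Jacobi fields of this sphere are the linear functions, and none of them is $K$-invariant except zero. The implicit function theorem therefore gives exactly one invariant solution near it for each large $H$, and this solution is admissible. So the number is one.

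It remains to study the volume. The geodesic symmetry at $o$ preserves admissibility and acts on generating curves by exchanging $\alpha$ and $\beta$. By uniqueness, each generating curve is symmetric. Hence $s_1=\ell/2$, $p(s_1)=r(s_1)$ and $\rho>0$ on $(0,s_1)$. Let $-\chi$ be the normal velocity of the family $\Sigma_H$. Then $L\chi=1$, $\chi$ is symmetric about $s_1$, and $\mathcal V'(H)$ is a negative multiple of $\int_0^{s_1}\chi w\,ds$.

If $\chi(s_1)\le0$, Lemma~\ref{lem:max} would give $\chi\le0$, contradicting $\int q\chi w\,ds=\int w\,ds>0$. So $\chi(s_1)>0$. If $\chi>0$ on $(0,s_1]$ we are done. Otherwise let $s_2$ be its last zero in $(0,s_1)$. By Lemma~\ref{lem:max}, $\chi\le0$ on $(0,s_2)$. The function $U=La=m(p-r/2)$ is decreasing on $(0,s_1)$ by \eqref{eq:pr}, and it is positive at $s_1$. Therefore $U(s_2)>0$ and $\chi\,(U(s_2)-U)\ge0$ on $(0,s_1)$. Green's formula, with $\chi'(s_1)=0$, now gives
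\[
U(s_2)\int_0^{s_1}\chi w\,ds\ge\int_0^{s_1}\chi\,(La)\,w\,ds=\int_0^{s_1}aw\,ds+(w\chi\ka\tau)(s_1)>0 .
\]
Thus $\mathcal V'(H)<0$.
\end{proof}

\section{Proof of the main result}

We keep the normalization of the previous section, under which the sectional curvatures of $M$ fill the interval $[-1,0]$. We denote by $E_H$ the domain enclosed by the sphere $\Sigma_H$ of Lemma~\ref{lem:family}.

\begin{theorem}\label{th:main}
Let $M$ be $SL(3,\mathbb{H})/Sp(3)$, with $m=4$, or $E_{6(-26)}/F_4$, with $m=8$. For a set $E\subset M$ of positive finite volume, the following are equivalent.
\begin{enumerate}
\item[(i)] $E$ is an isoperimetric region.
\item[(ii)] $E$ is a bounded open set with smooth boundary, and it is stable.
\item[(iii)] $E$ is the image under an element of $G$ of $E_H$, for some $H>2m$.
\end{enumerate}
The map $H\mapsto|E_H|$ is a decreasing bijection from $(2m,\infty)$ onto $(0,\infty)$. In particular, $M$ has exactly one isoperimetric region of each volume, up to isometries. It is invariant under the isotropy group of a point, and its boundary is an analytic sphere with positive definite second fundamental form.
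\end{theorem}

\begin{proof}
Assume (i) or (ii). Then $E$ is bounded and stable. By Lemma~\ref{lem:symmetry}, after moving $E$ by an element of $G$ we may suppose that it is $K$-invariant. By Lemma~\ref{lem:admissible}, its boundary is an admissible sphere. Lemma~\ref{lem:family} then gives (iii).

Isoperimetric regions exist for every volume, so the map $H\mapsto|E_H|$ is onto. It is strictly decreasing by Lemma~\ref{lem:family}. Hence an isoperimetric region of volume $|E_H|$ must be congruent to $E_H$. This shows that (iii) implies (i). Since $E_H$ is smooth and isoperimetric regions are stable, (iii) also implies (ii).

The second fundamental form of $\Sigma_H$ is positive definite by Lemma~\ref{lem:convex}. The sphere is analytic because smooth solutions of analytic elliptic equations are analytic \cite{morrey}.
\end{proof}

\begin{theorem}\label{th:profile}
For the two spaces in Theorem~\ref{th:main}, the isoperimetric profile $I_M$ is real analytic on $(0,\infty)$. It satisfies $I_M''<0$, and $I_M'$ decreases from $+\infty$ to $2m$.
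\end{theorem}

\begin{proof}
By Theorem~\ref{th:main}, $I_M(\mathcal V(H))=P(E_H)$. Both $\mathcal V(H)$ and $P(E_H)$ are analytic in $H$, and $\mathcal V'<0$, by Lemma~\ref{lem:family}. So $I_M$ is analytic. The first variation formula gives $I_M'(\mathcal V(H))=H$, and hence $I_M''(\mathcal V(H))=1/\mathcal V'(H)<0$.
\end{proof}

The last result applies, for instance, to $M\times\rr$. This is the cone of positive definite Hermitian $3\times3$ matrices over the quaternions or the octonions, with its symmetric metric.

\begin{theorem}\label{th:product}
Let $M$ be one of the spaces in Theorem~\ref{th:main}, and let $M'$ be any complete Riemannian manifold. Then every bounded isoperimetric region of $M\times M'$ is invariant under the isotropy group of some point of $M$, acting on the first factor.
\end{theorem}

\begin{proof}
Let the fields $V_e$ act on the first factor. In the proof of Lemma~\ref{lem:trace}, the covector $\nu$ acquires a component along $M'$. This component is constant along the flows and does not affect the others, so the lemma holds unchanged. The proof of Lemma~\ref{lem:symmetry} then applies, with $o$ a minimum point of $p\mapsto\int_E\psi(p,x)\,dx\,dx'$.
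\end{proof}

\end{document}
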